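\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\ep}{\hfill$\square$\medskip}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cW}{{\cal W}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The Localization Lengths of the Chalker--Coddington Model with Random Saddle Heights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Chalker--Coddington network with random saddle heights of arbitrary width $W$. We prove dynamical localization at all energies $|\eps|\ge\eps_0$, with $\eps_0$ independent of $W$, and determine the localization length up to constant factors in this whole range. For small $E=\eps/W$, every eigenfunction decays on the length $W^{-1}|E|^{-7/3+o(1)}$ predicted by Mil'nikov and Sokolov. The averaged eigenfunction correlator decays on the classical length $|E|^{-4/3+o(1)}$.
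\end{abstract}

\section{Introduction, the model and the results}

Chalker and Coddington \cite{cc} described an electron in a strong magnetic field and a smooth random potential by a network. The electron drifts along level lines, collects random phases, and tunnels at saddle points. Their main question was how the localization length grows towards the center of a Landau band; see \cite{kok} for a review. Without tunneling this is a percolation problem with exponent $4/3$ \cite{t}. Mil'nikov and Sokolov \cite{ms} argued that tunneling raises the exponent by one, to $7/3$. Their argument is semiclassical and neglects interference. The numerical value in \cite{cc} is $2.5\pm0.5$.

Asch, Bourget and Joye proved spectral localization on cylinders \cite{abj1}. Using the fractional moment method of \cite{aim,hjs}, they then proved dynamical localization in the plane when all saddles have the same height and the energy is far from it \cite{abj2}. Joye, Schaefer and Warzel \cite{jsw} treat scattering walks on general graphs at large disorder. For Landau Hamiltonians, Combes and Hislop \cite{ch} and Wang \cite{w} used percolation circuits as barriers, and Germinet, Klein and Schenker \cite{gks} proved dynamical delocalization. These works do not give matching upper and lower bounds on the localization length near the band center.

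We obtain such bounds for the network with random saddle heights, a version studied numerically in \cite{lwk}. They hold throughout the band, except in a window of the size of the tunneling scale of one saddle. We do not prove the conjectured localization inside that window, and we do not determine the exponent as $\eps\to0$ at fixed $W$.

To define the model, identify each face of $\bZ^2$ with its center. A \emph{link} is a pair $x=(v,f)$, where the vertex $v$ is a corner of the face $f$. We picture it as an arrow that crosses the segment $[v,f]$ at its midpoint and has $v$ on its left. Distances between links are sup-distances between these midpoints. The arrow ends on an edge $e=\{v,v'\}$, which separates $f$ from a face $f'$. Given angles $\varphi_e\in(0,\pi/2)$, put $(t_e,r_e)=(\cos\varphi_e,\sin\varphi_e)$. On $l^2$ of the set of links, define
\begin{equation}\label{def:u}
U=D_\omega S,\qquad S\delta_{(v,f)}=t_e\,\delta_{(v,f')}+i\,r_e\,\delta_{(v',f)} .
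\end{equation}
Here $D_\omega$ is diagonal, with independent entries $\omega_x$ uniform on the unit circle $\bT$. The block of $S$ at $e$ is a unitary map from the inputs $(v,f),(v',f')$ to the outputs $(v,f'),(v',f)$. For constant angles, the relabeling $(v,f)\mapsto v+f+(\frac12,\frac12)$ turns $U$ into the operator of \cite{abj2}.

We make the angle of each unit cell random. The \emph{cell} $v\in\bZ^2$ consists of the two edges joining $v$ to $v+(1,0)$ and $v+(0,1)$. Let $\xi_v$ be i.i.d.\ integrable random variables, independent of $\omega$, with a bounded even density that is bounded below near $0$. Gaussian and uniform laws are examples. For a width $W\ge0$, an energy $\eps\in\mathbb R$ and an edge $e$ of the cell $v$, set
\begin{equation}\label{def:r}
u_v=W\xi_v,\qquad r_e^2=\frac1{1+e^{\eps+u_v}},\qquad t_e^2=\frac1{1+e^{-\eps-u_v}} .
\end{equation}
This is the transmission law of a saddle \cite{fh}, with energies measured in units of the tunneling scale. Thus large $W$ corresponds to a strong magnetic field.

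Two cells share a vertex exactly when they differ by $\pm(1,0)$, $\pm(0,1)$ or $\pm(1,-1)$. The same holds for sharing an adjacent face. So the cells form a triangular lattice. For site percolation on it with $p>\frac12$, let $L(p)$ be the correlation length: the least $n\ge1$ such that $[0,n]^2$ has an open horizontal crossing with probability at least $0.99$. For $a>0$ put
\[
p(a)=\bP(u_0\le a),\qquad \ell(a)=L\big(\min\{p(a),\tfrac34\}\big).
\]
The eigenfunction correlator, its mean decay rate, and the decay rate of a function $\phi$ are
\[
Q(x,y)=\sup_{h\in C(\bT),\,\|h\|_\infty\le1}|\langle\delta_x,h(U)\delta_y\rangle|,
\]
\[
\bar\gamma=\liminf_{|x-y|\to\infty}\frac{-\log\bE\,Q(x,y)}{|x-y|},\qquad
\gamma(\phi)=\liminf_{|x|\to\infty}\frac{-\log|\phi(x)|}{|x|}.
\]

\begin{theorem}\label{thm:main}
There are positive constants $\eps_0,c,C$, depending only on the law of $\xi_0$, such that for all $W\ge0$ and $|\eps|\ge\eps_0$ the following holds with $\ell=\ell(|\eps|)$.
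\begin{enumerate}
\item Almost surely $U$ has simple pure point spectrum.
\item $\bE\,Q(x,y)\le Ce^{-c|x-y|/\ell}$ for all links $x,y$. If $|\eps|\le cW$, then $c/\ell\le\bar\gamma\le C/\ell$.
\item Almost surely every eigenfunction $\phi$ satisfies
\[
c\,\frac{|\eps|}{\ell}\le\gamma(\phi)\le C\,\frac{|\eps|}{\ell}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The length $\ell$ depends only on $E=\eps/W$, and $\ell=|E|^{-4/3+o(1)}$ as $E\to0$ \cite{k,sw}. Hence, uniformly in $W\ge\eps_0/|E|$,
\[
\frac1{\gamma(\phi)}=\frac1W\,|E|^{-7/3+o(1)},\qquad \frac1{\bar\gamma}=|E|^{-4/3+o(1)} .
\]
The two lengths become comparable at $|\eps|=\eps_0$, where they equal $W^{4/3+o(1)}$.
\end{remark}

The case $W=0$ contains the planar theorem of \cite{abj2}. For $|\eps|=\eps_0$ and large $W$, almost half of the saddles favor each turn, so $U$ is far from both decoupled networks $\varphi=0,\pi/2$. One of our bounds extends to the central window.

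\begin{theorem}\label{thm:window}
For $W\ge0$ and $|\eps|\le\eps_0$, almost surely every eigenfunction of $U$ satisfies $\gamma(\phi)\le C/\ell(1)$.
\end{theorem}

Section \ref{sec:res} treats arbitrary fixed angles. It bounds the resolvent from above by the tunneling amplitudes across any system of cuts. It also bounds the resolvent from below by the amplitudes along one lattice path and one dual path, with no loss for the area between them; this is how interference is controlled. A circuit at the scale $\ell$ may contain a diverging number of saddles with substantial tunneling. Section \ref{sec:circ} constructs circuits that avoid all but boundedly many of them, which is why no factor $\log W$ appears. Sections \ref{sec:iter} and \ref{sec:low} combine these estimates.

Unless stated otherwise, constants are independent of $W$ and $\eps$. We may assume $\eps\ge0$. Indeed, the reflection $(x_1,x_2)\mapsto(\frac12-x_2,\frac12-x_1)$ exchanges vertices with faces and preserves cells and arrows. Combined with multiplication of $U$ by $-i$ and complex conjugation, it exchanges $r$ and $t$. In law, this replaces $\eps$ by $-\eps$.

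\section{Resolvent estimates for fixed angles}\label{sec:res}

In this section the angles are deterministic and $\bE_\omega$ is the average over the phases. Let $U_\Lambda$ be the compression of $U$ to a set $\Lambda$ of links. Fix $y\in\Lambda$, and let $P_y^\perp$ be the projection that deletes the coordinate $y$. For $|z|<1$ put
\[
G_\Lambda=(1-zU_\Lambda)^{-1},\qquad
\psi^z_\Lambda=(1-zP_y^\perp U_\Lambda)^{-1}\delta_y,\qquad
\rho(z)=z\,(S\psi^z_\Lambda)(y).
\]
Thus $\psi^z_\Lambda(y)=1$, and $\psi^z_\Lambda=zU_\Lambda\psi^z_\Lambda$ away from $y$. Neither $\psi^z_\Lambda$ nor $\rho$ depends on $\omega_y$. We omit $\Lambda$ when it contains all links.

\begin{propo}\label{p:one}
There is an absolute constant $C_0$ such that, for all $x,w\in\Lambda$:
\begin{enumerate}
\item $G_\Lambda\delta_y=\psi^z_\Lambda/(1-\omega_y\rho)$ and $|\rho|\le1$;
\item $\int|\psi^z_\Lambda(w)|^2d\omega_w\le1$ and $\iint|G_\Lambda(w,y)|^{1/2}d\omega_w\,d\omega_y\le C_0$;
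\item as a function of $\omega_w$, $\psi^z_\Lambda(x)$ has the form $(a+a'\omega_w)/(1-\beta\omega_w)$ with $|\beta|<1$.
\end{enumerate}
\end{propo}

\noindent{\bf Proof.} Write $\psi=\psi_\Lambda^z$. We have $(1-zU_\Lambda)\psi=(1-\omega_y\rho)\delta_y$ and
\[
|\rho|^2+\|\psi\|^2-1=\|zU_\Lambda\psi\|^2\le\|\psi\|^2 .
\]
This proves 1.

Let $w\ne y$. Let $h_1,h_2$ solve $h=zU_\Lambda h$ away from $\{y,w\}$, with values $(1,0)$ and $(0,1)$ at $(y,w)$. They do not depend on $\omega_y$ or $\omega_w$. Put $\alpha=z(Sh_1)(w)$ and $\beta=z(Sh_2)(w)$. The inequality $\|zU_\Lambda h\|\le|z|\,\|h\|$ for $h=c_1h_1+c_2h_2$ gives
\[
|c_1\alpha+c_2\beta|^2\le|z|^2(|c_1|^2+|c_2|^2).
\]
Hence $|\alpha|^2+|\beta|^2<1$. Moreover
\[
\psi=h_1+\psi(w)h_2,\qquad \psi(w)=\frac{\omega_w\alpha}{1-\omega_w\beta}.
\]
This proves 3 and gives $\int|\psi(w)|^2d\omega_w=|\alpha|^2/(1-|\beta|^2)\le1$. The rest of 2 follows because $\int|1-\omega\rho|^{-1/2}d\omega$ is bounded uniformly in $|\rho|\le1$. The case $w=y$ is immediate. \ep

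By 2, for almost every $\omega$ each function $z\mapsto\psi^z(x)$ lies in the Hardy space $H^2$. We denote its radial limits by the same symbol. Rotating $z$ has the same effect as rotating all phases. Therefore
\[
\psi_y(x):=\lim_{s\uparrow1}\psi^s(x)
\]
exists almost surely, $\bE_\omega|\psi_y(x)|^2\le1$, and $\psi^z$ has the law of $\psi_y$ for every $z\in\bT$. The next statement is a version of the Simon--Wolff argument \cite{siw}.

\begin{propo}\label{p:spec}
Almost surely all eigenvalues of $U$ are simple. If $\psi_y$ lies almost surely in a Borel set of sequences, then almost surely so does every eigenfunction $\phi$ with $\phi(y)=1$. If $\psi_y\in l^2$ almost surely for every $y$, then $U$ almost surely has pure point spectrum, and
\begin{equation}\label{eq:q}
\bE_\omega Q(x,y)=\bE_\omega|\psi_y(x)| .
\end{equation}
\end{propo}

\noindent{\bf Proof.} Let $\sigma_y$ be the spectral measure of $\delta_y$. Since $\int G(y,y)\,d\omega_y=1$ for all $|z|<1$, the average of $\sigma_y$ over $\omega_y$ is normalized Lebesgue measure. As $\psi^z$ does not depend on $\omega_y$, the limit $\psi^{\bar\lambda}$ almost surely exists for $\sigma_y$-almost every $\lambda$. For measurable $\Phi\ge0$ we get
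\begin{equation}\label{eq:transfer}
\bE_\omega\int\Phi(\psi^{\bar\lambda})\,d\sigma_y(\lambda)=\bE_\omega\Phi(\psi_y).
\end{equation}
The eigenprojection at $\lambda$ is $P_\lambda=\lim_{s\uparrow1}(1-s)(1-s\bar\lambda U)^{-1}$ in the strong sense. At each atom of $\sigma_y$, Proposition \ref{p:one} therefore gives
\begin{equation}\label{eq:proj}
P_\lambda\delta_y=\sigma_y(\{\lambda\})\,\psi^{\bar\lambda}.
\end{equation}

The eigenvalues having an eigenfunction that vanishes at $y$ form a countable set independent of $\omega_y$. Almost surely this set is $\sigma_y$-null. So if an eigenfunction has $\phi(y)=1$, no other eigenfunction with the same eigenvalue vanishes at $y$. The eigenvalue is then simple, and $\phi=\psi^{\bar\lambda}$ by (\ref{eq:proj}). With (\ref{eq:transfer}), this proves the first two assertions.

If $|z|=1$ and $\psi^z\in l^2$, then $\psi^z=zU\psi^z$ away from $y$, and unitarity forces $|\rho(z)|=1$. Under the last hypothesis, the density $(1-|\rho|^2)/|1-\omega_y\rho|^2$ of the absolutely continuous part of $\sigma_y$ thus vanishes. So $\sigma_y$ is singular. Consequently $|G(y,y)|$ diverges radially at $\bar\lambda$, that is $\omega_y\rho(\bar\lambda)=1$, for $\sigma_y$-almost every $\lambda$. Also $\psi^{\bar\lambda}\in l^2$ for these $\lambda$, by (\ref{eq:transfer}). Hence they are eigenvalues, and $\sigma_y$ is atomic. Finally,
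\[
Q(x,y)=\sum_\lambda|P_\lambda(x,y)|=\int|\psi^{\bar\lambda}(x)|\,d\sigma_y(\lambda),
\]
which gives (\ref{eq:q}). \ep

Our upper bound is an expansion of the type used in \cite{asfh}. Let $\cW$ be any set of edges. The components of $\bZ^2$ after removal of $\cW$ are called \emph{rooms}, and a link $(v,f)$ belongs to the room of $v$. A \emph{chain} from $y$ to $x$ is a sequence of edges of $\cW$ leading from the room of $y$ to the room of $x$ through distinct rooms. It is empty if these two rooms coincide.

\begin{propo}\label{p:up}
With the sum taken over all chains $F$ from $y$ to $x$,
\[
\bE_\omega|\psi_y(x)|^{1/2}\le2C_0\sum_F\ \prod_{e\in F}C_0\,r_e^{1/2}.
\]
\end{propo}

\noindent{\bf Proof.} Let $\Lambda$ be finite, and let $R$ be the set of its links in the room of $y$. If $x\in R$, then $\bE_\omega|G_\Lambda(x,y)|^{1/2}\le C_0$. Otherwise
\[
G_\Lambda(x,y)=z\sum_{w\in R,\ w'\in\Lambda\setminus R}G_{\Lambda\setminus R}(x,w')\,U(w',w)\,G_\Lambda(w,y).
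\]
Each edge $e$ leaving the room contributes at most one pair $(w,w')$, for which $|U(w',w)|=r_e$. There are no other terms. The factor $G_{\Lambda\setminus R}$ does not depend on $\omega_w$ or $\omega_y$. By Proposition \ref{p:one},
\[
\bE_\omega|G_\Lambda(x,y)|^{1/2}\le\sum_eC_0\,r_e^{1/2}\,\bE_\omega|G_{\Lambda\setminus R}(x,w'_e)|^{1/2}.
\]
Iterate this inequality; each step removes one room. Then let $\Lambda$ increase to all links, use $|\psi^z(x)|\le2|G(x,y)|$, and apply Fatou's lemma as $z\uparrow1$. \ep

The lower bound combines Herman's subharmonicity method \cite{h} with Mahler's estimate for the coefficients of a polynomial \cite{m}. Let $y=(v,f)$ and $x=(v',f')$, with $v\ne v'$ and $f\ne f'$. Let $\pi$ be a self-avoiding lattice path from $v$ to $v'$. Let $\pi^*$ be a self-avoiding dual path from $f$ to $f'$ that does not cross $\pi$. Together with the segments $[v,f]$ and $[v',f']$, they form a Jordan curve. Define its \emph{action} by
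\[
A=\sum_{e\in\pi}\log\frac1{r_e}+\sum_{e^*\in\pi^*}\log\frac1{t_e},
\]
where $e^*$ is the dual edge crossing $e$.

\begin{propo}\label{p:low}
If the arrow $y$ points into the curve, then $\bE_\omega\log|\psi_y(x)|\ge-A$. More generally, for every event $H$ that depends on $k$ phases,
\begin{equation}\label{eq:cond}
\bE_\omega\big[1_H\log|\psi_y(x)|\big]\ge-A\,\bP(H)-Ck .
\end{equation}
\end{propo}

\noindent{\bf Proof.} The segments of the links cut the plane into squares. There is one square for each edge $e$. Its diagonals are $e$ and $e^*$, and its sides are the inputs and outputs of $e$. Each of the two triangles cut off by $e$ has one input and one output, joined by the amplitude $ir_e$. For the triangles cut off by $e^*$ the amplitude is $t_e$.

The interior of the curve consists of whole squares and of one triangle for each edge of $\pi$ or $\pi^*$. Let $\Lambda$ consist of $x$, $y$ and the links with interior segments. Each link of $\Lambda\setminus\{x,y\}$ is an input of one of these pieces and an output of one. The link $y$ is only an input, so by counting $x$ is only an output. The submatrix of $S$ with rows $\Lambda'=\Lambda\setminus\{y\}$ and columns $\Lambda\setminus\{x\}$ thus has one block for each piece. Whole squares give unitary blocks. Hence its determinant has modulus $e^{-A}$.

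By Cramer's rule, $\psi^z_\Lambda(x)=N/\Delta$, where $\Delta=\det(1-zU_{\Lambda'})$ and $N$ is affine in each phase. The coefficient of $\prod_{w\in\Lambda'}\omega_w$ in $N$ has modulus $|z|^{|\Lambda'|}e^{-A}$. Applying $\int\log|a+a'\omega|\,d\omega\ge\log|a'|$ successively to all phases gives
\[
\bE_\omega\log|N|\ge|\Lambda'|\log|z|-A .
\]
Also $\bE_\omega\log|\Delta|=0$, because $\log|\Delta|$ is harmonic in $|z|<1$, vanishes at $0$, and has a rotation invariant law.

Now multiply all phases outside $\Lambda$ by $\zeta$. Then $\log|\psi^z(x)|$ is subharmonic near $|\zeta|\le1$ and equals $\log|\psi^z_\Lambda(x)|$ at $\zeta=0$. Therefore
\[
\bE_\omega\log|\psi^z(x)|\ge|\Lambda'|\log|z|-A .
\]
By part 3 of Proposition \ref{p:one}, averaging $\log|\psi^z(x)|$ over one phase changes it by at most $C$ in $L^1$. Averaging over the $k$ phases that determine $H$ changes it by at most $Ck$, and the result is independent of $H$. This proves (\ref{eq:cond}) for $\psi^z$, up to an error $|\Lambda'|\log|z|$. Let $z\uparrow1$. The positive parts of $\log|\psi^z(x)|$ are uniformly integrable, so Fatou's lemma applies. The first assertion is the case $k=0$. \ep

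\section{Circuits of small weight}\label{sec:circ}

Let $B_n=[-n,n]^2$. Let $\alpha_4(n)$ be the critical probability of four alternating arms from a site to distance $n$. We use the following facts about site percolation on the triangular lattice, for $\frac12<p\le p'\le\frac34$ and $n\ge10$.
\begin{itemize}
\item[(P1)] At density $1-p$, the box $B_{7n}$ contains an open path of diameter at least $n/4$ with probability at most $Ce^{-cn/L(p)}$.
\item[(P2)] At density $1-p$ and for $n\le L(p)$, the annulus $B_{6n}\setminus B_{5n}$ contains an open circuit around $0$ with probability at least some $c_1>0$.
\item[(P3)] $c\le(p-\frac12)L(p)^2\alpha_4(L(p))\le C$, and $L(p)\le C\big(\frac{p'-1/2}{p-1/2}\big)^2L(p')$.
\item[(P4)] In the monotone coupling of all densities, consider four disjoint arms from the neighbors of a site to distance $L(p)$, alternately open at density $p$ and closed at density $1-p$. Such arms exist with probability at most $C\alpha_4(L(p))$.
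\end{itemize}
For (P1), (P2) and the first part of (P3), see \cite{k,n}. The second part of (P3) follows from the first, from quasi-multiplicativity, and from the four-arm exponent $5/4$ \cite{sw}. Fact (P4) is the near-critical stability of Garban, Pete and Schramm \cite[Section 8]{gps1}, \cite{gps2}.

The quantity $\min\{p(a),\frac34\}-\frac12$ is comparable to $\min\{a/W,1\}$. Hence (P3) gives
\begin{equation}\label{eq:double}
\ell(a)\le\ell(b)\le C(a/b)^2\ell(a)\qquad(0<b\le a).
\end{equation}
Write $D_n=B_{7n}\setminus B_{4n}$. A circuit in an annulus will always surround the hole. The \emph{$b$-weight} of a circuit $\cC$ of cells is
\[
w_b(\cC)=\sum_{v\in\cC}(1+|u_v|/b)^{-6}.
\]
We obtain circuits of small weight by the deletion rule that defines minimal spanning trees. Similar counts of four-arm points occur in \cite{gps2,dlw}; see \cite{ccd} for the relation between near-critical passage times and $L(p)$.

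\begin{propo}\label{p:circ}
Let $b>0$, $|b'|\le b$ and $n\ge\max\{10,2\ell(b)\}$. Let $P_0$ be the probability that $B_{6n}\setminus B_{5n}$ contains a circuit on which $u\le b'$. For every $K>0$, with probability at least
\[
P_0-Ce^{-cn/\ell(b)}-\frac CK\Big(\frac n{\ell(b)}\Big)^2,
\]
the annulus $D_n$ contains a circuit $\cC$ on which $u\le b'$ and for which $w_b(\cC)\le K$.
\end{propo}

\noindent{\bf Proof.} Suppose that the circuit in the definition of $P_0$ exists. Suppose also that $B_{7n}$ contains no path of diameter at least $n/4$ on which $u\le-b$. By (P1), both hold with probability at least $P_0-Ce^{-cn/\ell(b)}$. Put
\[
O=\{v\in B_{6n}\setminus B_{5n}:u_v\le b'\}\cup\{v\in D_n:u_v\le-b\}.
\]
Every circuit in $O$ stays within distance $n/4+1$ of $B_{6n}\setminus B_{5n}$. It is therefore at distance at least $n/2$ from the boundary of $D_n$.

Examine the cells of $O$ in decreasing order of $u$. Delete a cell whenever a circuit remains without it. The final set is a circuit $\cC$, and $u\le b'$ on it.

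Let $a\ge b$, and let $v\in\cC$ satisfy $|u_v|<a$. Let $O_v$ be the set present when $v$ was examined. Since $O_v\setminus\{v\}$ contains no circuit, some self-avoiding path crosses $D_n$ and avoids $O_v\setminus\{v\}$. It meets $\cC$ exactly at $v$. Each of its other cells either was never in $O$, or was deleted before $v$ was examined. In both cases $u>-a$ there. So $v$ has two arms on which $u>-a$, one inside and one outside $\cC$. It also has two arms along $\cC$, on which $u\le a$. These four arms are disjoint and alternate. They reach distance $\ell(a)$, because $\ell(a)\le n/2$.

Let $M_a$ count all cells of $D_n$ that satisfy $|u_v|<a$ and have such arms. The arms do not depend on $u_v$. If $p(a)\le\frac34$, then (P3) and (P4) give
\[
\bE M_a\le Cn^2\,(2p(a)-1)\,\alpha_4(\ell(a))\le C\,(n/\ell(a))^2 .
\]
If $p(a)>\frac34$, then $\ell(a)$ is a constant and the same bound is trivial. Finally,
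\[
w_b(\cC)\le\sum_{k\ge1}2^{-6(k-1)}M_{2^kb}.
\]
By (\ref{eq:double}), the right side has mean at most $C\sum_k2^{-6k}2^{4k}(n/\ell(b))^2$. Markov's inequality completes the proof. \ep

We now pass to a coarse lattice. Put
\[
m=\max\{\eps,1\},\qquad b=m/2,\qquad n=\lceil K_1\ell(b)\rceil,
\]
and define $\eta$ by $44\,\eta^{1/18}=e^{-10}$. Call $j\in\bZ^2$ \emph{good} if $6nj+D_n$ contains a circuit $\cC_j$ with $u\le b$ and a circuit $\cC_j^*$ with $u\ge-b$, both of $b$-weight at most $K_2$. Otherwise call $j$ \emph{bad}.

Apply Proposition \ref{p:circ} with $b'=b$, both to $u$ and to $-u$. Here $1-P_0\le Ce^{-cn/\ell(b)}$, by duality and (P1). So we can fix $K_1\ge10$, and then $K_2$, such that $\bP(j\text{ is bad})\le\eta$ for all $W$ and $\eps$. By (\ref{eq:double}), $n$ is comparable to $\ell(m)$.

The states of distinct sites that are congruent modulo $3$ are independent. Thus, for every finite $\Gamma\subset\bZ^2$,
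\begin{equation}\label{eq:peierls}
\bP(\text{at least half of }\Gamma\text{ is bad})\le(2\eta^{1/18})^{|\Gamma|}=(e^{-10}/22)^{|\Gamma|}.
\end{equation}
At most $22^k$ connected sets of $k$ sites contain a given site, even if diagonal neighbors are allowed.

Consecutive cells of a circuit share a vertex and a face. Hence the edges of $\cC_j$ contain a lattice circuit $\pi_j$, and the duals of the edges of $\cC^*_j$ contain a dual circuit $\pi^*_j$. Both surround $6nj+B_{4n-2}$ and lie in $6nj+B_{7n+2}$. If $j,j'$ are good nearest neighbors, the interiors of $\pi_j$ and $\pi_{j'}$ overlap and neither contains the other. So these circuits intersect, and likewise $\pi^*_j$ and $\pi^*_{j'}$ intersect.

\begin{propo}\label{p:cost}
For good $j$,
\[
\sum_{e\in\pi_j}\log\frac1{r_e}+\sum_{e^*\in\pi_j^*}\log\frac1{t_e}\le Cm .
\]
If $\eps\ge1$, then also
\[
\sum_{e^*\in\pi^*_j}C_0\,r_e^{1/2}\le q:=Ce^{-\eps/12}.
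\]
\end{propo}

\noindent{\bf Proof.} On $\cC_j$ we have $u\le m/2$. If $u\ge-2m$, then $\log(1/r)\le2m$ and $(1+|u|/b)^{-6}\ge5^{-6}$. If $u<-2m$, then
\begin{equation}\label{eq:tail}
\log(1/r)\le e^{-|u|/2}\le C(1+|u|/b)^{-6},
\end{equation}
because $b\ge\frac12$. So the first sum is at most $Cm\,w_b(\cC_j)$. The second sum is treated in the same way.

If $\eps\ge1$, then on $\cC_j^*$ we have $u\ge-\eps/2$, so $\eps+u\ge(\eps+|u|)/3$. Consequently
\[
r^{1/2}\le e^{-(\eps+|u|)/12}\le Ce^{-\eps/12}(1+|u|/b)^{-6}.
\]
Summing over $\cC_j^*$ gives the last bound. \ep

\section{The iteration procedure}\label{sec:iter}

Fix $\eps_0\ge300$ so large that $22\,e^9q^{1/18}\le e^{-\eps/300}$ for all $\eps\ge\eps_0$.

\begin{propo}\label{p:decay}
For $\eps\ge\eps_0$ and all links $x,y$,
\[
\bE|\psi_y(x)|^{1/2}\le Ce^{-|x-y|/(7n)} .
\]
Moreover, $\gamma(\psi_y)\ge c\,\eps/n$ almost surely.
\end{propo}

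\noindent{\bf Proof.} We may assume $|x-y|\ge70n$. Apply Proposition \ref{p:up}, taking for $\cW$ the edges crossed by the circuits $\pi^*_j$ of the good sites.

For each chain $F$, choose a lattice path from the vertex of $y$ to the vertex of $x$ whose edges in $\cW$ are exactly those of $F$. Let $\Gamma(F)$ be the set of $j$ for which this path meets the tile $6nj+[-3n,3n)^2$. This set is connected, contains the tile of $y$, and has at least $|x-y|/(7n)\ge10$ elements.

Fix such a set $\Gamma$, and let $g(\Gamma)$ be its number of good sites. The circuit $\pi_j^*$ surrounds the tile $j$ and lies in the union of the nine tiles around $j$. Since $|\Gamma|>9$, the path crosses $\pi_j^*$ for every good $j\in\Gamma$. An edge is crossed by at most nine circuits. So $\Gamma(F)=\Gamma$ implies $|F|\ge g(\Gamma)/9$.

It also implies that $F$ is contained in the set $\cW_\Gamma$ of edges crossed by the circuits of the good sites within distance one of $\Gamma$. There are at most $9|\Gamma|$ such sites. A chain is determined by its set of edges, and $q\le1$. Proposition \ref{p:cost} therefore gives
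\[
\sum_{F:\,\Gamma(F)=\Gamma}\ \prod_{e\in F}C_0r_e^{1/2}
\le q^{g(\Gamma)/9}\prod_{e\in\cW_\Gamma}\Big(1+\frac{C_0r_e^{1/2}}q\Big)
\le q^{g(\Gamma)/9}e^{9|\Gamma|}.
\]
It follows that
\begin{equation}\label{eq:animals}
\bE_\omega|\psi_y(x)|^{1/2}\le2C_0\sum_\Gamma e^{9|\Gamma|}q^{g(\Gamma)/9}.
\end{equation}

For $|\Gamma|=k$, (\ref{eq:peierls}) gives $\bE\,q^{g(\Gamma)/9}\le q^{k/18}+(e^{-10}/22)^k$. So all sets of size $k$ together contribute at most $4C_0e^{-k}$ to the mean of (\ref{eq:animals}). This proves the first assertion.

By (\ref{eq:peierls}) and the Borel--Cantelli lemma, for almost all heights, every large connected $\Gamma$ containing the tile of $y$ has $g(\Gamma)\ge|\Gamma|/2$. For these heights and all large $|x-y|$, (\ref{eq:animals}) gives
\[
\bE_\omega|\psi_y(x)|^{1/2}\le C\exp\Big(-\frac{\eps\,|x-y|}{2100\,n}\Big).
\]
Markov's inequality and the Borel--Cantelli lemma, now for the phases, prove the second assertion. \ep

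\section{Lower bounds on the resolvent}\label{sec:low}

Let $y=(0,f)$ with $f=(\pm\frac12,-\frac12)$, and let $x$ be a translate of $y$ to the right. We apply Proposition \ref{p:low} with $\pi$ in the half-plane $\{x_2\ge0\}$ and $\pi^*$ in $\{x_2\le-\frac12\}$. The curve then crosses the line $x_2=-\frac14$ only at $y$ and $x$. The arrow $y$ points to the right, hence into the curve. For links whose face lies above their vertex, exchange up with down and left with right.

\begin{propo}\label{p:typ}
For all $\eps\ge0$ and all $y$, almost surely $\gamma(\psi_y)\le Cm/n$.
\end{propo}

\noindent{\bf Proof.} Let $x_k$ be the translate of $y$ by $(6nk,0)$, and put $h=\lceil\sqrt k\,\rceil$. Consider the coarse rectangle $\{0,\dots,k\}\times\{2,\dots,h+1\}$.

Suppose it has fewer than $h/2$ disjoint good nearest-neighbor crossings from left to right. By Menger's theorem and planar duality, some self-avoiding path, with diagonal steps allowed, then joins its top to its bottom and contains fewer than $h/2$ good sites. At least half of this path is bad. By (\ref{eq:peierls}), this has probability at most $Cke^{-h}$, which is summable in $k$.

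So, almost surely, for all large $k$ there are at least $h/2$ disjoint good crossings. One of them has at most $2(k+1)$ sites. The union of the circuits $\pi_j$ along it is connected. It meets the two vertical lattice segments of length $6n(h+1)$ that rise from $0$ and from $(6nk,0)$. These circuits and segments contain a path $\pi$ as required. Construct $\pi^*$ in the same way from the circuits $\pi_j^*$ in the lower half-plane.

By Proposition \ref{p:cost}, the action is at most $Cmk$ plus the action of the four vertical segments. For fixed $W$ and $\eps$, the latter has mean $O(\sqrt k)$. Thus, for almost all heights, there is a sequence of $k$ along which $A\le\kappa|x_k|$, where $\kappa=Cm/n$.

Fix such heights and such a sequence, and put
\[
X=\liminf_k\frac{\max\{-\log|\psi_y(x_k)|,0\}}{|x_k|}.
\]
Since $\bE_\omega|\psi_y(x_k)|^2\le1$, estimate (\ref{eq:cond}) and Fatou's lemma give $\bE_\omega[1_HX]\le\kappa\,\bP(H)$ for every event $H$ that depends on finitely many phases. Hence $X$ is integrable, and martingale convergence gives $X\le\kappa$ almost surely. As $\gamma(\psi_y)\le X$, the proof is complete. \ep

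The mean is larger than the typical value, because of rare heights for which the action per correlation length is bounded.

\begin{propo}\label{p:mean}
Let $1\le\eps\le cW$, with $c$ small enough. Put $N=\ell(2\eps)$ and $y=(0,(\frac12,-\frac12))$, and let $x_k$ be the translate of $y$ by $(6Nk,0)$. There is $c'>0$, depending on $W$ and $\eps$, such that
\[
\bE|\psi_y(x_k)|\ge c'e^{-Ck}\qquad(k\ge1).
\]
\end{propo}

\noindent{\bf Proof.} We use Proposition \ref{p:circ} at scale $N$, with $b'=-2\eps$. By (P2), $P_0\ge c_1$. Choose $K_3\ge10$ such that the exponential error in that proposition is at most $c_1/4$ whenever $N/\ell(b)\ge K_3$. For small $\eps/W$ we have $N\ge K_3L(\frac34)$. So there is a least $b$ of the form $2^i\eps$, $i\ge2$, with $\ell(b)\le N/K_3$. By (\ref{eq:double}), $N/\ell(b)\le C$.

Thus, with probability at least $c_1/2$, the annulus $D_N$ contains a circuit with $u\le-2\eps$ and $b$-weight at most $C$. By (\ref{eq:tail}), the sum of $\log(1/r_e)$ over the edges of its cells is at most a constant. The existence of a circuit with this last property is a decreasing event in $u$. Require it in each annulus $6N(i,2)+D_N$ with $0\le i\le k$.

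Require also that the vertical segments of length $12N$ rising from $0$ and $(6Nk,0)$ have total action at most $C'$. This event is decreasing, and it has probability at least $\frac12$ for a suitable $C'$ depending on $W$ and $\eps$. By Harris' inequality, all these events occur together with probability at least $\frac12(c_1/2)^{k+1}$. They provide a path $\pi$ of action at most $Ck+C'$, and they depend only on cells $v$ with $v_2\ge0$.

The same argument for $-u$ and the weights $\log(1/t_e)$ provides $\pi^*$. It uses only cells with $v_2\le-1$, so the two constructions are independent. When both succeed, Proposition \ref{p:low} and Jensen's inequality give
\[
\bE_\omega|\psi_y(x_k)|\ge e^{-2Ck-2C'} .
\]
Multiplying by the probability of success proves the claim. \ep

\noindent{\bf Proof of Theorems \ref{thm:main} and \ref{thm:window}.} Recall that $n$ is comparable to $\ell(m)$. Let $\eps\ge\eps_0$. By Proposition \ref{p:decay}, almost surely $\psi_y\in l^2$ for every $y$. Proposition \ref{p:spec}, applied for fixed heights, gives statement 1.

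By (\ref{eq:q}), H\"older's inequality and $\bE|\psi_y(x)|^2\le1$,
\[
\bE\,Q(x,y)=\bE|\psi_y(x)|\le\big(\bE|\psi_y(x)|^{1/2}\big)^{2/3}\le Ce^{-c|x-y|/\ell}.
\]
Proposition \ref{p:mean} and (\ref{eq:double}) give $\bar\gamma\le C/\ell$ when $\eps\le cW$. This proves statement 2.

Every eigenfunction is nonzero at some link $y$. So Proposition \ref{p:spec} transfers the bounds on $\gamma(\psi_y)$ in Propositions \ref{p:decay} and \ref{p:typ} to all eigenfunctions. This proves statement 3. For $0\le\eps\le\eps_0$, the same transfer of Proposition \ref{p:typ} gives $\gamma(\phi)\le Cm/\ell(m)\le C/\ell(1)$, by (\ref{eq:double}). This is Theorem \ref{thm:window}. \ep

\end{document}
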